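\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\cL}{\mathcal{L}}
\let\la=\langle
\let\ra=\rangle
\numberwithin{equation}{section}

\begin{document}

\title[The Exponent of Dimension Quotients]{Natural Retractions onto Lie Powers and the Exponent of Dimension Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study natural maps from truncated group rings to nilpotent groups, constructed by convolution, together with natural maps from tensor powers to Lie powers. The main result determines the exponent of the integral dimension quotients: $D_n(G)/\gamma_n(G)$ is annihilated by $\lcm(1,2,\ldots,n-2)$ for every group $G$, and this exponent is attained for every $n$. As an application, we show that $D_n(G)/\gamma_n(G)$ need not be central in $G/\gamma_n(G)$, which answers a question of Gupta and Kuz'min.
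\end{abstract}

\maketitle

\section{Introduction}

The dimension subgroup problem arises from comparing two filtrations of a group $G$. One is the lower central series $\gamma_n(G)$. The other consists of the \textit{dimension subgroups}
$$
D_n(G)=G\cap(1+\Delta(G)^n),
$$
where $\Delta(G)$ is the augmentation ideal of $\Z G$. One always has $\gamma_n(G)\subseteq D_n(G)$. Equality holds for free groups, by the work of Magnus and Witt, and for all groups when $n\leq 3$. It was expected to hold in general until Rips~\cite{Rips} found a finite $2$-group with $D_4\neq\gamma_4$, and Gupta~\cite{Gupta} later gave counterexamples for every $n\geq4$. The problem then became one of measuring the \textit{dimension quotients} $D_n(G)/\gamma_n(G)$. An account of its history can be found in~\cite{MP}.

Write $b(m)=\lcm(1,2,\ldots,m)$. The basic upper bound is the theorem of Sjogren~\cite{Sjogren} (see also~\cite{CH}), according to which the exponent of $D_n(G)/\gamma_n(G)$ divides
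\begin{equation}\label{equation1.1}
b(1)^{\binom{n-2}{1}}\,b(2)^{\binom{n-2}{2}}\cdots b(n-2)^{\binom{n-2}{n-2}}.
\end{equation}
For $n=4$ this number is $2$, which is sharp by the example of Rips. For $n=5$ it is $48$, and Tahara~\cite{Tahara} lowered it to $6$. In the other direction, Bartholdi and Mikhailov~\cite{BM} used the homotopy groups of spheres to show that every abelian group of bounded exponent embeds in some dimension quotient, for a suitable $n$. These results leave the following question: what is the least integer that annihilates the $n$th dimension quotient of every group? To our knowledge the answer has been known only for $n\leq4$, and the doubly exponential number~(\ref{equation1.1}) has remained the best bound valid for all groups and all $n$.

Our approach comes from the work of Li, Lei and Wu~\cite{LLW}, which continues that of Selick and Wu~\cite{SW}. They regard the tensor algebra as a functor to coalgebras, and construct natural self-maps of it by convolution. These maps are not multiplicative, but their effect on primitives is explicit, and this is enough to split off large parts of the Lie powers. They test natural maps on multilinear tensors, where naturality becomes a statement about symmetric groups. They do not consider group rings or dimension subgroups. We carry their method over to the integers, and ask by how much a natural retraction has to be multiplied in order to exist. Our main result is the following.

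\begin{thm}\label{theorem1.1}
Let $n\geq3$. For every group $G$ and every $x\in D_n(G)$,
$$
x^{\lcm(1,2,\ldots,n-2)}\in\gamma_n(G).
$$
Moreover there is a finite group $G$ with $\gamma_n(G)=1$ for which $D_n(G)$ contains an element of order exactly $\lcm(1,2,\ldots,n-2)$.
\end{thm}

Thus only the last factor of~(\ref{equation1.1}) is needed, and the optimal exponent is $e^{(1+o(1))n}$. Tahara's bound turns out to be sharp. More generally, for every prime $p$ there is a finite $p$-group with $D_{p+2}\neq\gamma_{p+2}$, and this is the first index that Sjogren's theorem allows.

Gupta and Kuz'min asked in~\cite[Problem 12.22]{Kourovka} whether $D_n(G)/\gamma_n(G)$ is always central in $G/\gamma_n(G)$, and whether its exponent always divides $2$. The second question was answered in~\cite{BM}. As far as we know the first has stayed open, and we answer it negatively in Theorem~\ref{theorem6.1}. The counterexample combines the groups of Theorem~\ref{theorem1.1} with the scaling maps $\lambda_\zeta$ of~\cite{LLW}.

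Several other ingredients have earlier sources. The convolution logarithm is the first Eulerian idempotent~\cite{Reutenauer}. Treating relators as free generators is a device of Sjogren's proof. Relations whose coefficients are carefully spaced powers of one integer occur in~\cite{Rips} and, systematically, in~\cite{BM}. The polynomial sequences of Lemma~\ref{lemma5.1} are those of Lazard~\cite{Lazard} and Leibman~\cite{Leibman}. Our proofs use only standard facts on free groups, free Lie rings and nilpotent groups.

Section~\ref{section2} collects what we need on Lie powers and truncated group rings. In section~\ref{section3} we construct a natural map from a truncated group ring to the corresponding nilpotent group, and deduce the upper bound. In section~\ref{section4} we measure the failure of the $k$th Lie power to be a natural summand of the $k$th tensor power, and express this failure by quadratic relations. Section~\ref{section5} turns these relations into groups and completes the proof of Theorem~\ref{theorem1.1}. The applications are in section~\ref{section6}.

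\section{The Structure on Truncated Group Rings}\label{section2}

Group commutators are $[x,y]=x^{-1}y^{-1}xy$, and $[x,{}_jy]$ denotes $[[x,y],\ldots,y]$ with $j$ copies of $y$. The standard facts recalled in this section can be found in~\cite[Chapter 5]{MKS} and~\cite{Reutenauer}.

\subsection{Tensor Powers and Lie Powers}
Let $V$ be a finitely generated free abelian group. Let $T_l(V)=V^{\otimes l}$, and let $L_l(V)\subseteq T_l(V)$ be the component of length $l$ of the free Lie ring on $V$. It is a direct summand as an abelian group, so
\begin{equation}\label{equation2.1}
T_l(V)\cap (L_l(V)\otimes\Q)=L_l(V).
\end{equation}
The symmetric group $\Sigma_l$ acts on $T_l(V)$ from the left by permuting positions. Let $\beta\in\Z\Sigma_l$ be the element with
$$
\beta(v_1\otimes\cdots\otimes v_l)=[[v_1,v_2],\ldots,v_l].
$$
Then $\beta^2=l\beta$, and $\beta\Q\Sigma_l$ has dimension $(l-1)!$. By the Jacobi identity, any \textit{Lie monomial} in $v_1,\ldots,v_l$, with any order and any bracketing, lies in $\beta\Z\Sigma_l\cdot(v_1\otimes\cdots\otimes v_l)$.

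For a subgroup $B\subseteq V$, let $T_l(V,B)$ be spanned by the pure tensors with a factor in $B$, and let $L_l(V,B)$ be spanned by the Lie monomials of length $l$ with an entry in $B$.

\begin{lem}\label{lemma2.1}
$T_l(V,B)\cap(L_l(V)\otimes\Q)=L_l(V,B)$.
\end{lem}
\begin{proof}
Choose a basis $\{v_i\}$ of $V$ such that $B$ is spanned by elements $e_iv_i$ with $e_i\geq0$. All the groups involved are graded by multidegree in the $v_i$. In a given multidegree, let $e$ be the greatest common divisor of the $e_i$ for which $v_i$ occurs. In that multidegree $T_l(V,B)$ equals $eT_l(V)$ and $L_l(V,B)$ equals $eL_l(V)$. The assertion follows from~(\ref{equation2.1}).
\end{proof}

\subsection{The Magnus Embedding}\label{subsection2.2}
Fix $m\geq1$. Let $F$ be a free group with a finite basis $\{y_i\}$, and let $V=F/\gamma_2(F)$ with the corresponding basis $\{v_i\}$. Put
$$
A=\Z F/\Delta(F)^{m+1},\qquad I=\Delta(F)/\Delta(F)^{m+1},\qquad \bar F=F/\gamma_{m+1}(F).
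$$
The substitution $y_i\mapsto\exp v_i$ identifies $A\otimes\Q$ with the truncated tensor algebra $\bigoplus_{l=0}^mT_l(V)\otimes\Q$. Let $\cL=\bigoplus_{l=1}^mL_l(V)\otimes\Q$. We use the following facts.
\begin{enumerate}
\item[(M1)] The monomials of length at most $m$ in the $y_i-1$ form a $\Z$-basis of $A$.
\item[(M2)] The set $\exp\cL$ is a group, and $\bar F$ embeds in $A\cap\exp\cL$.
\item[(M3)] For $l\leq m$, taking the component of length $l$ of $f-1$ gives an isomorphism $\gamma_l(F)/\gamma_{l+1}(F)\cong L_l(V)$, which sends commutators to Lie brackets.
\end{enumerate}
By (M1), we have $I^m=T_m(V)$, and the component of length $l$ of any element of $A$ lies in $\frac1{l!}T_l(V)$. Also the lowest nonzero component of an element of $A$ is integral. This holds for the grading by length, and equally for the grading defined by any positive weights on the $v_i$. Homomorphisms of free groups induce compatible maps on $A$, $\bar F$ and $\cL$.

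\begin{lem}\label{lemma2.2}
$A\cap\exp\cL=\bar F$.
\end{lem}
\begin{proof}
Let $1\neq z\in A\cap\exp\cL$. The lowest component of $z-1$, say of length $l$, is integral and equals the lowest component of $\log z$. So it lies in $L_l(V)$ by~(\ref{equation2.1}). By (M3), we can remove it by multiplying $z$ by an element of $\gamma_l(\bar F)$. After at most $m$ steps we reach $1$.
\end{proof}

\begin{lem}\label{lemma2.3}
Let $y\in\cL\cap m!\,I$. Then $\exp y\in\bar F$, and the elements $y$ and $\exp y-1$ generate the same ideal of $A$.
\end{lem}
\begin{proof}
We have $\exp y-1=y(1+\eta)$ with $\eta=\sum_{i=2}^m y^{i-1}/i!\in I$. Thus $1+\eta$ is a unit of $A$, and Lemma~\ref{lemma2.2} applies.
\end{proof}

\section{Convolution and Natural Retractions}\label{section3}

\subsection{The Convolution Logarithm}
The group ring $\Z F$ is a Hopf algebra with $\psi(f)=f\otimes f$ for $f\in F$. The convolution of two additive self-maps is therefore given on group elements by $(\phi\ast\phi')(f)=\phi(f)\phi'(f)$. Its unit is the augmentation $\epsilon$. The convolution powers $\id^{\ast i}\colon f\mapsto f^i$ are natural coalgebra maps. For $j\geq1$ put
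$$
\Pi_j=(\id-\epsilon)^{\ast j},\qquad\text{so that}\qquad \Pi_j(f)=(f-1)^j\quad\text{for }f\in F.
$$

\begin{lem}\label{lemma3.1}
The map $\Pi_j$ induces a natural additive map $A\to I^j$.
\end{lem}
\begin{proof}
Since $\Pi_j$ is an integral combination of the $\id^{\ast i}$, it suffices to show that these preserve $\Delta^l$, where $\Delta=\Delta(F)$ and $l\geq1$. The iterated comultiplication is a ring homomorphism. It sends $\Delta^l$ into the $l$th power of the augmentation ideal of $(\Z F)^{\otimes i}$, which is the sum of the $\Delta^{l_1}\otimes\cdots\otimes\Delta^{l_i}$ with $l_1+\cdots+l_i=l$. The multiplication sends this sum into $\Delta^l$.
\end{proof}

For $u\in A$ and an integer $c$, define
$$
\Log u=\sum_{j=1}^m\frac{(-1)^{j-1}}{j}\,\Pi_j(u),\qquad \rho_c(u)=\exp(c\Log u).
$$
The map $\Log$ is additive and $\Log f=\log f$ for $f\in\bar F$. Hence $\Log$ takes values in $\cL$. The map of sets $\rho_c\colon A\to\exp\cL$ is natural in $F$, and
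\begin{equation}\label{equation3.1}
\rho_c(0)=1,\qquad \rho_c(f-1)=f^c\quad\text{for }f\in\bar F.
\end{equation}
Whenever its values lie in $\bar F$, it is thus a natural retraction up to the $c$th power.

\begin{prop}\label{proposition3.2}
The maps $\rho_c$ have the following properties.
\begin{enumerate}
\item If $c=b(m)$, then $\rho_c(u)\in\bar F$ for all $u\in A$.
\item Let $m=ps$ be a power of a prime $p$, with $s\geq1$, and let $c=b(m-1)$. Then there are $c_1,c_2\in\Q$ such that
$$
\rho_c(u)-c_1\Pi_m(u)-c_2\Pi_s(u)^p\in A\quad\text{for all }u\in A.
$$
\end{enumerate}
\end{prop}
\noindent\textbf{Note.} The existence of some constant $c$ as in (1) is classical; see~\cite[Chapter 6]{Segal}. What matters here is its value.

\begin{proof}
Let $y=c\Log u$, and write $A_{(p)}=A\otimes\Z_{(p)}$.

(1). By Lemma~\ref{lemma2.2}, it is enough to show that $\exp y\in A_{(p)}$ for each prime $p$. Let $s$ be the largest power of $p$ with $s\leq m$. For $j\leq m$, the integer $c/j$ is divisible by $p$ unless $s$ divides $j$. Therefore
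$$
y=pa+z\qquad\text{with } a\in I,\ z\in I^s.
$$
Expand $y^j$ as a sum of words in $pa$ and $z$. Since $ps>m$, a word containing $z$ at least $p$ times is zero. So $y^j\in p^{j-p+1}A$ for $j\geq p$. The exponent of $p$ in $j!$ is at most $(j-1)/(p-1)$, which is at most $j-p+1$ for $j\geq p$. For $j<p$ the number $j!$ is prime to $p$. Hence $y^j/j!\in A_{(p)}$ for all $j$.

(2). Here $c=b(m)/p$, so the same argument shows that $\rho_c(u)$ is integral at all primes other than $p$. At the prime $p$ we have
$$
y=pa+z\pm\frac cm\Pi_m(u),\qquad a\in I,\quad z=\sum_{s\mid j,\ j<m}(-1)^{j-1}\frac cj\,\Pi_j(u)\in I^s.
$$
The last term of $y$ has length $m$, so it contributes only itself to $\exp y$. Among the words in $pa$ and $z$ that contain $z$ at least $p$ times, the only one that can be nonzero is $z^p=\pm(c/s)^p\Pi_s(u)^p$. The other words are estimated as before. Thus
$$
\rho_c(u)\equiv\pm\frac cm\Pi_m(u)\pm\frac{(c/s)^p}{p!}\Pi_s(u)^p\pmod{A_{(p)}}.
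$$
Choose $c_1,c_2\in\frac1p\Z$ congruent to these two coefficients modulo $\Z_{(p)}$. The expression in the statement is then integral at every prime.
\end{proof}

\subsection{The Upper Bound}

\begin{thm}\label{theorem3.3}
Let $n\geq3$ and let $x\in D_n(G)$. Then $x^{b(n-2)}\in\gamma_n(G)$.
\end{thm}
\begin{proof}
Put $m=n-1$ and $c=b(m-1)$. The relation $x-1\in\Delta(G)^n$ involves finitely many elements, so we may assume that $G=F/R$ with $F$ free of finite rank. Since $x\in D_2(G)=\gamma_2(G)$, we can lift $x$ to an element $g\in\gamma_2(F)$. The kernel of $\Z F\to\Z G$ is spanned by the elements $rf-f$ with $r\in R$ and $f\in F$. So in $A$ we have an equation
$$
g-1=\sum_in_i(r_if_i-f_i),\qquad n_i\in\Z,\ r_i\in R,\ f_i\in F.
$$
Let $\tilde F$ be the free group on new symbols $\tilde r_i,\tilde f_i$, with abelianization $\tilde V$. Let $\pi\colon\tilde F\to F$ send these symbols to $r_i,f_i$. Let $\kappa\colon\tilde F\to\tilde F$ send each $\tilde r_i$ to $1$ and fix each $\tilde f_i$. Then $\Ker\kappa$ is the normal closure of the $\tilde r_i$, so $\pi(\Ker\kappa)\subseteq R$. Put
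$$
\tilde u=\sum_in_i(\tilde r_i\tilde f_i-\tilde f_i),\qquad z=\rho_c(\tilde u).
$$
By naturality and~(\ref{equation3.1}), we have $\kappa(z)=1$ and $\pi(z)=g^c$.

Suppose first that $m$ is not a prime power, so that $c=b(m)$. By Proposition~\ref{proposition3.2}(1), $z$ is represented by some $h\in\tilde F$. Since $\kappa(z)=1$, it is also represented by $h\kappa(h)^{-1}\in\Ker\kappa$. Applying $\pi$ gives $g^c\in R\gamma_{m+1}(F)$.

Now let $m=ps$ be a power of $p$. Apply Proposition~\ref{proposition3.2}(1) with $m-1$ in place of $m$. As above, we obtain $h\in\Ker\kappa$ that agrees with $z$ in all lengths less than $m$. Then
$$
z=h(1+\ell)=h+\ell\qquad\text{with }\ell\in L_m(\tilde V)\otimes\Q.
$$
By Proposition~\ref{proposition3.2}(2), the element
$$
t=\ell-c_1\Pi_m(\tilde u)-c_2\Pi_s(\tilde u)^p
$$
lies in $T_m(\tilde V)$. It is annihilated by $\kappa$, so every monomial in $t$ involves one of the $\tilde r_i$. Therefore $\pi(t)\in T_m(V,B)$, where $B$ is the image of $R$ in $V$.

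Since $g-1\in I^2$, both $\Pi_m(g-1)$ and $\Pi_s(g-1)^p$ are equal to $(g-1)^m=0$. Hence $\pi(\ell)=\pi(t)$, and Lemma~\ref{lemma2.1} gives $\pi(\ell)\in L_m(V,B)$. By (M3), $1+\pi(\ell)$ is represented by a product of commutators each having an entry in $R$. Thus $g^c=\pi(h)(1+\pi(\ell))$ again comes from $R\gamma_{m+1}(F)$.
\end{proof}

\section{Lie Powers and Quadratic Relations}\label{section4}

Throughout this section $k\geq2$ is fixed.

\subsection{Natural Maps from $T_k$ to $L_k$}
As in~\cite[Section 2]{LLW}, we test natural maps on multilinear tensors. Let $M$ be the group spanned by the monomials $e_{\sigma(1)}\otimes\cdots\otimes e_{\sigma(k)}$, $\sigma\in\Sigma_k$, in symbols $e_1,\ldots,e_k$. It is the free $\Z\Sigma_k$-module on $\alpha_0=e_1\otimes\cdots\otimes e_k$. Put $w_0=\beta\alpha_0$.

\begin{lem}\label{lemma4.1}
The element $w_0$ has order $k$ in the group $M/(\beta\,\Z\Sigma_k\,w_0)$.
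\end{lem}
\noindent\textbf{Note.} Equivalently, $k$ is the least positive integer that is the restriction to $L_k$ of a natural map $T_k\to L_k$. In the language of~\cite{LLW}, it measures how far $L_k$ is from being $T_k$-projective over $\Z$.

\begin{proof}
We have $kw_0=\beta w_0$. Conversely, suppose that $ew_0=\beta aw_0$ with $e\in\Z$ and $a\in\Z\Sigma_k$. Then $e\beta=\beta a\beta$. So left multiplication by $\beta a$ maps $\Q\Sigma_k$ into $\beta\Q\Sigma_k$, and acts on that subspace as the scalar $e$. Its trace is therefore $e(k-1)!$. The trace of left multiplication by an element of $\Z\Sigma_k$ is divisible by $k!$, and so $k$ divides $e$.
\end{proof}

Since $\Q/\Z$ is injective and $M$ is free abelian, there is a homomorphism $\mu_0\colon M\to\Q$ with
\begin{equation}\label{equation4.1}
\mu_0(\beta\,\Z\Sigma_k\,w_0)\subseteq\Z,\qquad \mu_0(w_0)\equiv1/k\pmod\Z.
\end{equation}

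\subsection{Quadratic Relations}
The next step replaces the single relation $w_0$, which has length $k$, by relations of length two that are pure tensors.

\begin{prop}\label{proposition4.2}
There exist a finitely generated free abelian group $X$, elements $x_j\in X$ indexed by $j=\pm1,\ldots,\pm J$, an element $w\in L_k(X)$ and a homomorphism $\mu\colon T_k(X)\to\Q$ such that
$$
w\in W,\qquad \mu(\beta W)\subseteq\Z,\qquad \mu(w)\equiv1/k\pmod\Z.
$$
Here $W$ is the $\Sigma_k$-submodule of $T_k(X)$ generated by the subgroups $x_j\otimes x_{-j}\otimes T_{k-2}(X)$.
\end{prop}
\begin{proof}
Let $X=M\oplus\Z\varepsilon_2\oplus\cdots\oplus\Z\varepsilon_k$, with basis given by the monomials of $M$ and the $\varepsilon_i$. Let $\tau_i$ be the transposition $(1\ i)$. For the pairs $(x_j,x_{-j})$ take
$$
(\alpha,\alpha'),\qquad(\varepsilon_i,\varepsilon_i),\qquad(\alpha+\varepsilon_i,\ \varepsilon_i-\tau_i\alpha),\qquad(w_0,\varepsilon_2),
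$$
where $\alpha,\alpha'$ run over the monomials of $M$ and $2\leq i\leq k$. For $\alpha\in M$ write
$$
\la\alpha\ra=\alpha\otimes\varepsilon_2\otimes\cdots\otimes\varepsilon_k\in T_k(X),
$$
and put $w=\beta\la\alpha_0\ra$.

Place a pair of the third kind in positions $1$ and $i$, with $\varepsilon_l$ in every other position $l$. Modulo the pairs of the first two kinds, the resulting tensor is
\begin{equation}\label{equation4.2}
\la\alpha\ra-\tau_i\la\tau_i\alpha\ra.
\end{equation}
Hence $\tau_i\la\alpha\ra\equiv\la\tau_i\alpha\ra$ modulo $W$. The $\tau_i$ generate $\Sigma_k$, so $a\la\alpha\ra\equiv\la a\alpha\ra$ for all $a\in\Z\Sigma_k$. In particular $w\equiv\la w_0\ra$, and this lies in $W$ by the last pair.

The tensors $\sigma\la\alpha\ra$, for $\sigma\in\Sigma_k$ and $\alpha$ a monomial, are distinct members of the basis of $T_k(X)$. Define a $\Sigma_k$-map $\Phi\colon T_k(X)\to M$ by $\Phi(\sigma\la\alpha\ra)=\sigma\alpha$, with $\Phi=0$ on all other basis tensors. Consider a tensor containing one of our pairs, with basis elements in the other positions.

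For the first two kinds of pair, $\Phi$ vanishes on it. For the third kind, $\Phi$ vanishes on it unless the other entries are exactly the $\varepsilon_l$ with $l\neq i$. In that case its image is a permutation of the image of~(\ref{equation4.2}), which is $\alpha-\tau_i\tau_i\alpha=0$. For the last pair, the image is $0$ or of the form $\sigma w_0$. Thus $\Phi(W)\subseteq\Z\Sigma_kw_0$. Also $\Phi(w)=w_0$. By~(\ref{equation4.1}), the map $\mu=\mu_0\circ\Phi$ has the required properties.
\end{proof}

\subsection{Weighted Letters}\label{subsection4.3}
Fix $n\geq k+2$, and put $m=n-1$ and $d=n-k\geq2$. Take the data of Proposition~\ref{proposition4.2}. Choose a positive integer $D$ such that $D\mu$ has integral values, and let
$$
q=D\cdot m!\cdot b(m)^k,\qquad V=X\oplus\bigoplus_{0<|j|\leq J}\Z a_j,\qquad \bar a_j=q^{j-4J}a_j\in V\otimes\Q.
$$
We introduce the following \textit{letters}. Each letter $v$ has a value in $V$, a \textit{weight} $|v|$ and a \textit{cost}.
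$$
\begin{array}{c|c|c|c}
\text{letter}&\text{value}&\text{weight}&\text{cost}\\ \hline
\text{a basis element of }X&\text{itself}&1&0\\
a_j&q^{4J-j}\,\bar a_j&1&4J-j\\
u_j&q^{8J+j}(x_j+\bar a_j)&2\text{ if }j<0,\ \ d\text{ if }j>0&8J+j\\
t'_j&q^{12J-j-1}\,\bar a_j&d&12J-j-1\\
t_j&q^{12J-j}\,\bar a_j&d+1&12J-j
\end{array}
$$
The letters of weight $1$ form a basis of $V$ and are called \textit{light}. The others are called \textit{heavy}. They lie in $q^2V$, because
\begin{equation}\label{equation4.3}
u_j=q^{8J+j}x_j+q^{4J+2j}a_j,\qquad t'_j=q^{8J-1}a_j,\qquad t_j=qt'_j.
\end{equation}
The weight and the cost of a word or a Lie monomial in the letters are the sums over its entries.

\begin{lem}\label{lemma4.3}
The element $q^{16J}w$ is an integral combination of words of length $k$ and weight $n$, each of which contains a letter $t_j$ or a letter $u_j$ with $j<0$.
\end{lem}
\begin{proof}
From~(\ref{equation4.3}),
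$$
q^{16J}x_j\otimes x_{-j}=u_j\otimes u_{-j}-q^{4J-j}x_j\otimes t_{-j}-q^{4J+j}t_j\otimes x_{-j}-t_j\otimes a_{-j}.
$$
Expand $x_{\pm j}$ on the right in the basis of $X$. Every term then has weight $d+2$ and contains a letter of the required kind. Adding $k-2$ basis elements of $X$, in any positions, gives weight $n$. The assertion follows since $w\in W$.
\end{proof}

\begin{lem}\label{lemma4.4}
There is a linear map $\nu\colon T_k(V)\otimes\Q\to\Q$ with $\nu(q^{16J}w)\equiv1/k$ modulo $\Z$, such that for every Lie monomial $\omega$ of length $k$ in the letters,
$$
\nu(\omega)\in\Z\ \text{ if $\omega$ has weight }n,\qquad \nu(\omega)\in(q/D)\Z\ \text{ if $\omega$ has weight greater than }n.
$$
\end{lem}
\begin{proof}
Let $V'=X\oplus\bigoplus_j\Z\bar a_j$. Define a $\Sigma_k$-map $\Psi\colon T_k(V')\to T_k(X)$ on basis tensors as follows. It is the identity on $T_k(X)$. Suppose that a basis tensor has exactly two factors outside $X$, namely $\bar a_i$ and $\bar a_j$, and that $i+j<0$. Then $\Psi$ replaces these factors by $x_i$ and $x_j$, and changes the sign. All other basis tensors are sent to $0$. Extend $\Psi$ over $\Q$ and put
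$$
\nu=q^{-16J}\mu\circ\Psi.
$$
Then $\nu(q^{16J}w)=\mu(w)$.

Let $\omega$ have weight at least $n$. A letter of cost $e$ lies in $q^eV'$. So if $\omega$ has cost greater than $16J$, then $\nu(\omega)\in(q/D)\Z$, and we are done. Assume that the cost is at most $16J$. The letters $a_j$, $u_j$, $t'_j$ and $t_j$ have cost at least $3J$, $7J$, $10J$ and $11J$, respectively. Since $n>k$, there is at least one heavy letter in $\omega$.

\textit{Case 1: $\omega$ has at least two heavy letters.} The bound on the cost forces its entries to be $u_i$, $u_j$ and $k-2$ basis elements of $X$, with $i+j\leq0$. If $i+j<0$, the contributions of $x_i\otimes x_j$ and $\bar a_i\otimes\bar a_j$ to $\Psi(\omega)$ cancel, and $\nu(\omega)=0$. If $i+j=0$, then $\omega$ has weight exactly $n$ and $\Psi(\omega)\in q^{16J}\beta W$. So $\nu(\omega)\in\Z$.

\textit{Case 2: $\omega$ has exactly one heavy letter.} Its weight must be at least $d+1$, so it is some $t_i$. The bound on the cost allows at most one letter $a_j$. If there is none, then $\Psi(\omega)=0$. If there is one, the cost is $16J-i-j$. Hence $i+j\geq0$, and again $\Psi(\omega)=0$.
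\end{proof}

\section{Proof of Theorem~\ref{theorem1.1}}\label{section5}

An \textit{$N$-series} of a group $H$ is a chain of subgroups $H=H_1\supseteq H_2\supseteq\cdots$ with $[H_i,H_j]\subseteq H_{i+j}$. We first show that every $N$-series is induced by the lower central series of a larger group.

Let $H^{\Z}$ be the group of functions $\Z\to H$ under pointwise multiplication. Form the semidirect product $H^\Z\rtimes\la S\ra$ in which $(S^{-1}fS)(z)=f(z+1)$. For $i\geq1$, $j\geq0$ and $h\in H_{i+j}$, call
$$
h^{(j)}\colon z\longmapsto h^{\binom zj}
$$
a \textit{basic function of weight $i$}. Let $\hat H$ be the subgroup generated by $S$ and all the basic functions.

\begin{lem}\label{lemma5.1}
Every basic function of weight $i$ lies in $\gamma_i(\hat H)$, and $\gamma_i(\hat H)\subseteq H_i^{\Z}$ for $i\geq2$.
\end{lem}
\begin{proof}
We have $[h^{(j)},S]=h^{(j-1)}$, where $h^{(-1)}=1$. So $h^{(j)}=[h^{(i+j-1)},{}_{i-1}S]$, and $h^{(i+j-1)}$ is basic of weight $1$ when $h\in H_{i+j}$. This proves the first assertion.

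Let $Q$ be the group generated by the basic functions. Let $\{Q_i\}$ be the smallest $N$-series of $Q$ in which $Q_i$ contains the basic functions of weight $i$. By minimality, $Q_i\subseteq H_i^\Z$. Conjugation by $S^{\pm1}$ sends a basic function of weight $i$ to a product of such functions. By minimality again, $S$ normalizes every $Q_i$.

Let $Q'_i$ be the preimage in $Q_i$ of the fixed points of $S$ on $Q_i/Q_{i+1}$. It contains $Q_{i+1}$ and the basic functions of weight $i$, so in particular $Q'_1=Q$. The commutator pairings
$$
Q_i/Q_{i+1}\times Q_j/Q_{j+1}\longrightarrow Q_{i+j}/Q_{i+j+1}
$$
commute with $S$, so $\{Q'_i\}$ is an $N$-series. Hence $Q'_i=Q_i$. It follows that $\hat H/Q_2$ is abelian and that $[Q_i,\hat H]\subseteq Q_{i+1}$. Thus $\gamma_i(\hat H)\subseteq Q_i$ for $i\geq2$.
\end{proof}

Now keep the notation of subsection~\ref{subsection4.3}. Let $F$ be the free group with one generator for each light letter. Use subsection~\ref{subsection2.2} with $m=n-1$, and write
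$$
H=\bar F=F/\gamma_n(F),\qquad\text{so that}\qquad A=\Z H/\Delta(H)^n.
$$
A light letter is the logarithm of a generator, and so $b(m)V\subseteq I$. By the choice of $q$, the heavy letters and the element $q^{16J}w$ lie in $\cL\cap m!\,I$. Lemma~\ref{lemma2.3} shows that $\exp v\in H$ for every letter $v$, and that
$$
g=\exp(q^{16J}w)\in H.
$$

\begin{prop}\label{proposition5.2}
The element $g$ has the following properties.
\begin{enumerate}
\item There is an $N$-series $\{H_i\}$ of $H$, with $\exp v\in H_{|v|}$ for every letter $v$, such that $g^e\in H_n$ only if $k$ divides $e$.
\item Let $s\geq1$, and let $\phi\colon H\to G$ be a homomorphism such that $\phi(\exp v)\in\gamma_{s|v|}(G)$ for every letter $v$. Then $\phi(g)\in D_{sn}(G)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1). Let $P$ be the free nilpotent group of class $m$ with one generator for each letter. Embed it, as in subsection~\ref{subsection2.2}, in the truncated tensor algebra on the letters regarded as independent symbols. Let $P_i$ consist of those $f\in P$ for which all terms of $f-1$ have weight at least $i$. This is an $N$-series. Replacing each letter by its value defines an algebra map to $A\otimes\Q$ that preserves length and maps $P$ onto $H$. Let $H_i$ be the image of $P_i$.

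Let $f\in P_n$, and let $\ell$ be the component of length $k$ of $\log f$. All terms of $\log f$ have weight at least $n$. Its component of weight $n$ agrees with that of $f-1$, and so is integral. Moreover $k!\,b(k)\,\ell$ is integral, because $\ell$ comes from the terms $\pm(f-1)^j/j$ with $j\leq k$. By~(\ref{equation2.1}),
$$
\ell=\ell_0+\frac{\ell_1}{k!\,b(k)},
$$
where $\ell_0$ and $\ell_1$ are integral combinations of Lie monomials of weight $n$ and of weight greater than $n$, respectively. Since $k!\,b(k)$ divides $q/D$, Lemma~\ref{lemma4.4} shows that $\nu$ takes an integral value on the image of $\ell$. If $f$ maps to $g^e$, that image is $eq^{16J}w$, and the value is $e/k$ modulo $\Z$. Hence $k$ divides $e$.

(2). Write $\xi_v=\exp v-1$. Let $\Lambda_i\subseteq A$ be spanned by the products $\xi_{v_1}\cdots\xi_{v_l}$ with $|v_1|+\cdots+|v_l|\geq i$. Then $\Lambda_i\Lambda_j\subseteq\Lambda_{i+j}$ and $I^i\subseteq\Lambda_i$, and each $\Lambda_i$ is an ideal. We claim that $g-1\in\Lambda_n$. By Lemmas~\ref{lemma2.3} and~\ref{lemma4.3}, it suffices to show that each of the words in Lemma~\ref{lemma4.3} lies in $\Lambda_n$.

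For a heavy letter, $v\in\Lambda_{|v|}$ by Lemma~\ref{lemma2.3}. For a light letter, $v=\xi_v+\eta_v$ with $b(m)\eta_v\in\Lambda_2$. Substitute this for each light letter of the word and expand. The term without any $\eta_v$ lies in $\Lambda_n$. Every other term gains at least one unit of weight, at the price of a denominator dividing $b(m)^k$. The word contains a letter $u_j$ with $j<0$, or a letter $t_j$, and
$$
u_j\in q^2V\subseteq q\Lambda_1,\qquad t_j=qt'_j\in q\Lambda_d.
$$
So we may give up one unit of weight in that letter in exchange for a factor $q$, which clears the denominator. This proves the claim.

In $\Z H$, the element $g-1$ is therefore the sum of an element of $\Delta(H)^n$ and an integral combination of products $\xi_{v_1}\cdots\xi_{v_l}$ of weight at least $n$. By hypothesis $\phi(\xi_v)\in\Delta(G)^{s|v|}$. Also $\phi(H)\subseteq\gamma_s(G)$, so $\phi(\Delta(H))\subseteq\Delta(G)^s$. Thus $\phi(g)-1\in\Delta(G)^{sn}$.
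\end{proof}

\begin{lem}\label{lemma5.3}
Let $n\geq3$, $j\geq0$, $x\in D_n(G)$ and $y\in G$. Suppose that the order of $[x,{}_jy]$ modulo $\gamma_n(G)$ is divisible by a prime power $p^r$. Then there are such elements $x,y$ in a finite $p$-group $G$ with $\gamma_n(G)=1$.
\end{lem}
\begin{proof}
Choose a finitely generated subgroup $G_0$ containing $x$ and $y$ such that $x\in D_n(G_0)$. The element $[x,{}_jy]$ lies in $D_n(G_0)$. Its order modulo $\gamma_n(G_0)$ is finite by Theorem~\ref{theorem3.3}, and is divisible by $p^r$. The finitely generated nilpotent group $G_0/\gamma_n(G_0)$ is residually finite, so it has a finite quotient in which this order is unchanged. Project that quotient onto its Sylow $p$-subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.1}]
The first assertion is Theorem~\ref{theorem3.3}. For the second, let $p\leq n-2$ be a prime, and let $k$ be the largest power of $p$ with $k\leq n-2$. Take $H$, $\{H_i\}$ and $g$ as in Proposition~\ref{proposition5.2}, and let $\phi\colon H\to\hat H$ be the inclusion of the constant functions. By Lemma~\ref{lemma5.1}, we have $\phi(H_i)\subseteq\gamma_i(\hat H)$. Hence $\phi(g)\in D_n(\hat H)$ by Proposition~\ref{proposition5.2}(2) with $s=1$.

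If $\phi(g)^e\in\gamma_n(\hat H)$, then $g^e\in H_n$ by Lemma~\ref{lemma5.1}, and so $k$ divides $e$. Lemma~\ref{lemma5.3} with $j=0$ now gives a finite $p$-group $G_p$ with $\gamma_n(G_p)=1$ and an element of order $k$ in $D_n(G_p)$. The direct product of the $G_p$ over all primes $p\leq n-2$ is the required group.
\end{proof}

\section{Applications to Dimension Quotients}\label{section6}

In the proof above we embedded $H$ in $H^\Z$ by constant functions, which commute with $S$. The scaling maps of~\cite{LLW} give a second embedding, whose image does not commute with $S$.

\begin{thm}\label{theorem6.1}
Let $p$ be a prime and let $N=(p^2-p+2)^2$. There is a finite $p$-group $G$ with $\gamma_N(G)=1$, together with elements $x\in D_N(G)$ and $y\in G$, such that
$$
[x,{}_{p-1}y]\neq1.
$$
In particular $D_{16}(G)/\gamma_{16}(G)$ need not be central in $G/\gamma_{16}(G)$, and no fixed term of the upper central series contains all dimension quotients.
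\end{thm}
\begin{proof}
Let $k=p(p-1)$ and $n=k+2$, so that $N=n^2$. Take $H$, $\{H_i\}$ and $g$ as in Proposition~\ref{proposition5.2}. For $z\in\Z$, let $\lambda_z$ be the endomorphism of $H$ that raises each free generator to the $z$th power. On $A\otimes\Q$ it multiplies tensors of length $l$ by $z^l$. Hence
$$
\lambda_z(\exp v)=(\exp v)^z\ \text{ for every letter }v,\qquad \lambda_z(g)=g^{z^k}.
$$
Define a homomorphism $\phi\colon H\to H^\Z$ by $\phi(h)(z)=\lambda_z(h)$.

Form $\hat H$ from the stretched $N$-series $H'_i=H_{\lceil i/(n+1)\rceil}$. For a letter $v$ we have $\exp v\in H'_{(n+1)|v|}$. So $\phi(\exp v)=(\exp v)^{(1)}$ is a basic function of weight $(n+1)|v|-1\geq n|v|$. Thus $\phi(H)\subseteq\hat H$. By Lemma~\ref{lemma5.1} and Proposition~\ref{proposition5.2}(2) with $s=n$, we have $\phi(g)\in D_N(\hat H)$. On the other hand $N=(n+1)(n-1)+1$, so $H'_N=H_n$. Lemma~\ref{lemma5.1} then gives
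$$
\gamma_N(\hat H)\subseteq H_n^\Z.
$$

The function $[\phi(g),{}_{p-1}S]$ takes the value $g^\delta$ at $0$, where
$$
\delta=\sum_{z=0}^{p-1}(-1)^{p-1-z}\binom{p-1}{z}z^k.
$$
Since $p-1$ divides $k$, we have $z^k\equiv1$ modulo $p$ for $0<z<p$, and so $\delta\equiv\pm1$ modulo $p$. If the $e$th power of this function lies in $\gamma_N(\hat H)$, then $g^{e\delta}\in H_n$. Hence $k$ divides $e\delta$, and $p$ divides $e$. Lemma~\ref{lemma5.3} completes the proof.
\end{proof}

Theorem~\ref{theorem1.1} also determines which primes, and which abelian groups, occur in a given dimension quotient. The second statement below is the form of the embedding theorem of~\cite{BM} in which $n$ is prescribed.

\begin{cor}\label{corollary6.2}
Let $n\geq3$.
\begin{enumerate}
\item The equality $D_n(G)=\gamma_n(G)$ holds for all finite $p$-groups $G$ if and only if $n\leq p+1$.
\item An abelian group embeds in $D_n(G)/\gamma_n(G)$ for some group $G$ if and only if it is annihilated by $\lcm(1,2,\ldots,n-2)$.
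\end{enumerate}
\end{cor}
\begin{proof}
A prime $p$ divides $b(n-2)$ exactly when $n\geq p+2$. So (1) follows from Theorem~\ref{theorem3.3} and the groups $G_p$ of section~\ref{section5}. The condition in (2) is necessary by Theorem~\ref{theorem3.3}. Conversely, an abelian group annihilated by $b(n-2)$ is a direct sum of cyclic groups of orders dividing $b(n-2)$. It therefore embeds in the $n$th dimension subgroup of a restricted direct product of copies of the finite group in Theorem~\ref{theorem1.1}, and this product has $\gamma_n=1$.
\end{proof}

\begin{example}{\rm
For $n=4,5,6$, Sjogren's number~(\ref{equation1.1}) is $2$, $48$ and $995328$, while the exact exponents are $2$, $6$ and $12$. Thus there is a finite $3$-group of class at most $4$ with $D_5\neq1$, and there is a finite $2$-group of class at most $5$ in which $D_6$ has an element of order $4$. For $n=7,8,9,10$ the exact exponents are $60$, $60$, $420$ and $840$.\hfill$\Box$}
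\end{example}

\end{document}
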